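\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\Y}{\mathsf Y}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Simple Lyapunov spectrum with localised noise]
{Simple Lyapunov Spectrum for the 2D Navier--Stokes Equation
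with No-Slip Walls and Localised Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two dimensional Navier--Stokes equation in an arbitrary smooth
bounded domain with no-slip walls. It is driven by an arbitrary steady force and
by a white in time noise which may be confined to an arbitrarily small disc.
At every viscosity, and over every ergodic stationary measure, we prove that all
Lyapunov exponents are finite and simple. It follows that the projective process
and all Grassmannian processes have unique stationary laws over that measure, and
that every partial sum of exponents obeys an exact Furstenberg--Khasminskii formula.

Finiteness comes from a Carleman estimate: the part of a perturbation seen by the
noise is exponentially small in its frequency, but far larger than what viscosity
alone would leave. For simplicity, null controls generate transformations of the
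noise which fix the final velocity exactly and vary the derivative cocycle.
One commutator of these transformations rules out every multiple exponent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the description of turbulence proposed by Ruelle \cite{Rue78,ER85}, a
statistically steady flow is an invariant measure. Its instability, entropy
and dimension are to be read from the Lyapunov spectrum
$\lambda_1\ge\lambda_2\ge\cdots$ of that measure. The multiplicative ergodic
theorem \cite{Rue82,LL10} defines these numbers but says little about them.
They may coincide, and in infinite dimensions they may equal $-\infty$.
For products of random matrices, enough randomness makes the spectrum simple
\cite{Fur63,GR85,GM89}. It is natural to ask whether randomness does the same for
a fluid, and how much of it is needed.

Recent progress concerns the top exponent on the torus. Hairer, Punshon-Smith,
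Rosati and Yi \cite{HPRY} proved $\lambda_1>-\infty$ when every Fourier mode
is forced with power law amplitude. For such noise, Lian, Liu and Lu \cite{LLL}
and Punshon-Smith and Rosati \cite{PR} proved unique ergodicity of the projective
process and the Furstenberg--Khasminskii formula. Lian, Liu, Lu and Zhang
\cite{LLLZ} used this formula to construct forces on thin tori for which
$\lambda_1>0$ under weak noise in three modes. In all these works the noise fills
the whole fluid, and the proofs rely on the interactions between Fourier modes.

A laboratory fluid has walls and is stirred in a small region. In that setting
even the velocity process is delicate. Shirikyan \cite{Shi15} proved mixing for
bounded localised noise. Liu, Xiang and Zhang \cite{LXZ} treated a localised
Ornstein--Uhlenbeck force with slip walls, and single out white in time forcing
and no-slip walls as further difficulties. We study the Lyapunov spectrum of
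\begin{align}\label{eq:intro}
 \partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=f+\xi,\qquad
 \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,
\end{align}
in a smooth bounded domain $\Omega\subset\R^2$. Here $f$ is any steady force, and
$\xi$ is white in time and nondegenerate in some disc $\omega$. The noise may be
arbitrarily weak, and it may vanish outside a slightly larger disc.

Our main theorem says that for every $\nu>0$ and every ergodic stationary measure,
\[
 \lambda_1>\lambda_2>\lambda_3>\cdots>-\infty .
\]
In particular at most one exponent vanishes. Tangent planes of any dimension
forget their initial position exponentially fast, and have a unique stationary
law. This gives an exact formula for $\lambda_1+\dots+\lambda_n$ for every $n$.
See Theorem~\ref{thm:main} and Corollaries~\ref{cor:FK} and~\ref{cor:unforced}.
We know of no earlier published simplicity theorem for the untruncated
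Navier--Stokes cocycle, and of no earlier lower bound on $\lambda_1$ for general
forces under localised noise. We do not determine the sign of $\lambda_1$: its
positivity for a fixed noise at small viscosity is not settled here. We also do not
prove a spectral gap, and our noise has infinite rank.

There are two difficulties. The first is that a perturbation may escape to high
frequencies and decay faster than exponentially. The idea of \cite{HPRY} is that
noise returns some of it to low frequencies. With localised noise the perturbation
may be exponentially small in $\omega$, so no polynomial rate of return can be
expected. We compare two exponentials instead. A perturbation with Dirichlet
quotient $\Lambda$ which is about to collapse has size at least
$\exp(-C\Lambda^{1-\delta})$ in $\omega$, by the Carleman estimate of Imanuvilov,
Puel and Yamamoto \cite{IPY}. Korn's inequality turns this into a lower bound on a
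Malliavin derivative. A small ball estimate then shows that viscous decay is very
unlikely to go on for more than a short time. The argument applies to planes of
any dimension.

The second difficulty is simplicity. We use the invariance principle of
Ledrappier \cite{Led86,AV10} in both time directions, in the spirit of
\cite{BV04}. The principle was brought to stochastic fluids, for the Lagrangian
cocycle, in \cite{BBPS}. A multiple exponent forces the derivative over a unit time
interval to satisfy an equation whose coefficients depend only on the velocity
outside that interval. To contradict this we must vary the noise while fixing the
final velocity \emph{exactly}. We do so by integrating vector fields of null
controls on Wiener space. These fields are anticipative, and we follow \cite{LLL}
in treating them by Ramer's theorem. Controllability was used to compare
laws under localised noise in \cite{Shi15}.

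Without Fourier modes we cannot identify the Lie algebra generated by the noise,
as is done in \cite{LLL,PR}. This turns out to be unnecessary. The equation imposed
by a multiple exponent always has a normal of rank one over $\mathbb C$. A single
commutator of two oscillating stirring fields, together with unique continuation,
excludes every such normal.

\section{Preliminaries and main results}\label{sec:prelim}

Let $\Omega\subset\R^2$ be bounded and connected, with smooth boundary. Write
$C^\infty_{c,\sigma}(O)$ for the smooth divergence free fields compactly supported
in an open set $O$. Let $H$ be the $L^2$ closure of $C^\infty_{c,\sigma}(\Omega)$,
$\Pi$ the Leray projection, $A=-\Pi\Delta$ the Stokes operator, and
$B(u,v)=\Pi(u\cdot\nabla v)$. Put $V^r=D(A^{r/2})$, with norm $\|\cdot\|_r$, and
$\|\cdot\|=\|\cdot\|_0$. Recall that $V^r\subset H^r$ for $r\ge0$, and that $\Pi$ maps
$H^r$ into $V^r$ for $0\le r<1/2$. We mostly work in
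\[
 X=V^{5/4}\subset C(\overline\Omega)\cap W^{1,8/3}(\Omega).
\]
Pairings are extended bilinearly to complexifications.

We write \eqref{eq:intro} as
\begin{align}\label{eq:sns}
 \dd u+\bigl(\nu Au+B(u,u)\bigr)\dd t=f\dd t+Q\dd W,\qquad \nu>0,\quad f\in H,
\end{align}
where $W$ is a cylindrical Wiener process on a separable Hilbert space
$\mathcal U$. Our only assumption is that, for some nonempty open
$\omega\subset\Omega$,
\begin{align}\label{eq:Q}
 Q\in\HS(\mathcal U,V^{3/8}),\qquad
 \Pi\, C_c^\infty(\omega;\R^2)\subset\operatorname{Ran}Q .
\end{align}
For example, take $\xi=\chi\sum_{k,j}(1+|k|)^{-a}e_{k,j}\dot W^{k,j}$ with $a>2$.
Here $(e_{k,j})$ is the vector Fourier basis of a square containing $\Omega$, and
$\chi$ is any nonzero smooth cutoff.

Equation \eqref{eq:sns} is well posed in $H$ and has stationary measures
\cite{KS12}. They are carried by $X$, by Lemma~\ref{lem:moments}. The derivative
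cocycle $U(t,s)$ is the solution operator of
\begin{align}\label{eq:lin}
 \partial_tv+\nu Av=L_{u}v,\qquad L_uv=-B(u,v)-B(v,u).
\end{align}
Let $Sv=\frac12(\nabla v+\nabla v^{\mathsf T})$ be the strain. Integration by parts
and H\"older's inequality give
\begin{align}\label{eq:L}
 \ip{\beta}{L_uv}=2\int_\Omega u\cdot(S\beta)v,\qquad
 \|L_u\|_{V^1\to H}+\|L_u\|_{H\to V^{-1}}\le C\|u\|_X .
\end{align}
For $t>s$ the operator $U(t,s)$ is compact. Both it and its adjoint are injective,
by backward uniqueness \cite{BT73}. Over an ergodic stationary measure $\mu$, the
Lyapunov exponents $\lambda_n\in[-\infty,\infty)$ are defined by
\[
 \lambda_1+\dots+\lambda_n=\lim_{t\to\infty}\frac1t\log\|{\wedge^n}U(t,0)\|
 \qquad\text{almost surely}.
\]

Let $\Gr_n$ be the space of $n$ dimensional subspaces of $H$. The distance
between two subspaces is the norm of the difference of their orthogonal
projections. For $E\in\Gr_n$ put $E_t=U(t,0)E$, and let $J_t(E)$ be the Jacobian of
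$U(t,0):E\to E_t$. Then $(u_t,E_t)$ is a Markov process on $H\times\Gr_n$. For
$n=1$ it is the projective process.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:Q}, and let $\mu$ be an ergodic stationary measure of
\eqref{eq:sns}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every Lyapunov exponent is finite and simple:
$\lambda_n>\lambda_{n+1}>-\infty$ for all $n\ge1$.
\item For every $n$, the process $(u_t,E_t)$ has exactly one invariant
probability measure $\widehat\mu_n$ with first marginal $\mu$.
\item For $\mu$ almost every $u_0$, every $n$, and all $E,E'\in\Gr_n$, almost
surely
\[
 \lim_{t\to\infty}\frac1t\log J_t(E)=\sum_{i\le n}\lambda_i,\qquad
 \limsup_{t\to\infty}\frac1t\log\operatorname{dist}(E_t,E_t')
 \le\lambda_{n+1}-\lambda_n<0 .
\]
\end{enumerate}
\end{theorem}

The theorem yields a formula for the whole spectrum. If $e_1,\dots,e_n$ is an
orthonormal basis of $E$, define the Dirichlet trace
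$\cD(E)=\sum_i\|e_i\|_1^2\in(0,\infty]$.

\begin{corollary}\label{cor:FK}
Under $\widehat\mu_n$, both $\|u\|_X$ and $\cD(E)$ have moments of all orders, and
\[
 \lambda_1+\dots+\lambda_n
 =-\int\Bigl(\nu\cD(E)+\sum_{i=1}^n\int_\Omega e_i\cdot(Su)e_i\Bigr)
 \widehat\mu_n(\dd u,\dd E).
\]
\end{corollary}

When there is no steady force, the reference to $\mu$ can be removed.

\begin{corollary}\label{cor:unforced}
If $f=0$, then for every $n$ the process $(u_t,E_t)$ has exactly one invariant
probability measure, and Theorem~\ref{thm:main}\textup{(iii)} holds for every
$u_0\in H$.
\end{corollary}

We fix some conventions for the proofs. By rescaling we take $\nu=1$, and we may
suppose that $Q$ is injective. Shrink $\omega$ to a disc compactly contained in the
original set. The closed graph theorem gives an integer $m$ with
$\|Q^{-1}\Pi\phi\|_{\mathcal U}\le C\|\phi\|_{H^m}$ for $\phi\in C_c^\infty(\omega;\R^2)$.
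By duality,
\begin{align}\label{eq:Qstar}
 \|\beta\|_{H^{-m}(\omega)}\le C\|Q^*\beta\|_{\mathcal U},\qquad\beta\in H .
\end{align}

Let $\cH=L^2(0,1;\mathcal U)$ and $(\Gamma g)_t=\int_0^te^{-(t-r)A}Qg_r\dd r$. Let
$\Y$ be the closure of $\Gamma\cH$ in $C([0,1];X)$. The \emph{driver}
$z_t=\int_0^te^{-(t-r)A}Q\dd W_r$ has a centred Gaussian law $\bP$ on $\Y$, with
Cameron--Martin space $\Gamma\cH$. For $u_0\in X$ and $z\in\Y$, the equation
\begin{align}\label{eq:mild}
 u_t=e^{-tA}u_0+z_t+\int_0^te^{-(t-r)A}\bigl(f-B(u_r,u_r)\bigr)\dd r
\end{align}
has a unique solution $u^z\in C([0,1];X)$, with cocycle $U^z$. Since
$B:X\times X\to H$ is bounded, $u^z$ and $U^z(t,s)\in\cL(H)$ are smooth in $(u_0,z)$.
They and their derivatives are bounded on bounded sets. Put
\[
 \cP_u=\partial_t+A-L_u,\qquad \cP_u^*=-\partial_t+A-L_u^* .
\]
The derivative of $u^z$ in the direction $\Gamma g$ is the \emph{response} $y$
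defined by $\cP_uy=Qg$, $y_0=0$. The corresponding derivative of $U(T,0)$ is
\begin{align}\label{eq:dU}
 \dot U_T[y]=\int_0^TU(T,t)L_{y_t}U(t,0)\dd t,\qquad
 \|\dot U_T[y]\|_{\cL(H)}\le C\|y\|_{L^4((0,T)\times\Omega)} .
\end{align}
The bound follows from \eqref{eq:L}, Ladyzhenskaya's inequality and the energy
estimates for $U$ and $U^*$. Its constant depends only on $\sup_t\|u_t\|_X$.

\section{Observability and null controls}\label{sec:carleman}

This section is deterministic. It draws three consequences from one known
Carleman estimate: observability in a weak norm, null controls which depend
smoothly on the trajectory, and unique continuation for the strain.

Let $\mathcal E_T=L^2(0,T;V^2)\cap H^1(0,T;H)$. The following is a weakened form of
the estimate for the Stokes system in \cite{IPY}; see also \cite{CIPY,Puel}. It is
proved from the equation for $\curl v$, and the source need not be solenoidal.

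\begin{theorem}[Imanuvilov--Puel--Yamamoto]\label{thm:IPY}
Let $T>0$ and let $O'\Subset\Omega$ be a disc. There are constants $k,s_0,C\ge1$ and a
weight $\alpha(t,x)=-a(x)\ell(t)^{-k}$ as follows. The function
$a\in C^\infty(\overline\Omega)$ is positive, equal to a constant $a_\partial$ on
$\partial\Omega$, and less than $a_\partial$ in $\Omega$. The function
$\ell\in C^\infty([0,T])$ is positive in $(0,T)$, and equals $t$ near $0$ and $T-t$
near $T$. For $s\ge s_0$ put $\sigma=s\ell^{-k}$ and
\[
 I_s(v)=\int_0^T\!\!\int_\Omega e^{2s\alpha}
 \bigl(|\nabla v|^2+\sigma|\curl v|^2+\sigma^2|v|^2\bigr).
\]
If $v\in\mathcal E_T$ and $\partial_tv+Av=\Pi G$ with $G\in L^2((0,T)\times\Omega;\R^2)$,
then
\[
 I_s(v)\le C\int_0^T\!\!\int_\Omega e^{2s\alpha}|G|^2
 +C\int_0^T\!\!\int_{O'}e^{2s\alpha}\sigma^3\bigl(|v|^2+|\nabla v|^2\bigr).
\]
\end{theorem}

For backward equations we replace $\ell(t)$ by $\ell(T-t)$ without comment.
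The next lemma adds the transport terms, at a cost polynomial in the velocity and
with no time derivative of $u$.

\begin{lemma}\label{lem:obs}
Let $T>0$, let $O\Subset\Omega$ be a disc, and let $j\ge0$ be an integer. Use the
weight of a smaller concentric disc $O'$. There is $C$ with the following property.
Suppose that $R\ge1$, $\|u\|_{L^\infty(0,T;X)}\le R$ and $s\ge CR^4$. If
$v\in\mathcal E_T$ solves $\cP_uv=\Pi G$ or $\cP_u^*v=\Pi G$, then
\begin{align}\label{eq:obs}
 I_s(v)\le C\|e^{s\alpha}G\|_{L^2}^2+C\int_0^T\|v_t\|_{H^{-j}(O)}^2\dd t .
\end{align}
\end{lemma}

\begin{proof}
First let $u=0$. Take $\chi\in C_c^\infty(O)$ equal to one on $O'$. The function
$\zeta=\curl v$ solves $\partial_t\zeta-\Delta\zeta=\curl G$. Test this equation with
$w\zeta$, where $w=\chi^2\sigma^{-2}e^{2s\alpha}$. Since
$|\partial_tw|+|\nabla w|^2/w\le Ce^{2s\alpha}$, we get
\[
 \iint w|\nabla\zeta|^2\le C\iint e^{2s\alpha}\bigl(|\zeta|^2+|G|^2\bigr).
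\]
Put $\widetilde v=\chi e^{s\alpha}v$. As $\Delta v=\nabla^\perp\zeta$, it follows that
\[
 \int_0^T\sigma^{-2}\|\widetilde v\|_{H^2}^2\le CI_s(v)+C\|e^{s\alpha}G\|_{L^2}^2 .
\]
By interpolation, there is $N$ such that the local term in Theorem~\ref{thm:IPY}
is at most
\[
 C\int_0^T\sigma^5\|\widetilde v\|_{H^1}^2
 \le\varepsilon\int_0^T\sigma^{-2}\|\widetilde v\|_{H^2}^2
 +C_\varepsilon\int_0^T\sigma^{2N}\|\widetilde v\|_{H^{-j}(\R^2)}^2 .
\]
The first term is absorbed for small $\varepsilon$. In the second,
$\sigma^N\|\chi e^{s\alpha}\|_{C^j}$ is bounded uniformly in $s$ and $t$, because
$s\alpha=-a\sigma$. This proves \eqref{eq:obs} for $u=0$.

For general $u$, use the identities
\[
 u\cdot\nabla v=(\curl v)u^\perp+\sum_iu_i\nabla v_i,\qquad
 \sum_iu_i\nabla v_i=\nabla(u\cdot v)-\sum_iv_i\nabla u_i .
\]
Since $L_u^*v=2\Pi((Sv)u)$, they show that $L_uv=\Pi G_uv$ and $L_u^*v=\Pi G_u'v$.
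Here $G_uv$ and $G'_uv$ are bilinear in $(u,v)$ and bounded pointwise by
$C(|u||\curl v|+|\nabla u||v|)$. Apply
$\|g\|_{L^8}\le C\|g\|_{L^2}^{1/4}\|\nabla g\|_{L^2}^{3/4}$ to $g=e^{s\alpha}v$ and use
$\nabla u\in L^{8/3}$. This gives
\begin{align}\label{eq:absorb}
 \|e^{s\alpha}G_uv\|_{L^2}^2+\|e^{s\alpha}G'_uv\|_{L^2}^2\le CR^2s^{-1/2}I_s(v),
\end{align}
which is absorbed when $s\ge CR^4$.
\end{proof}

The variational construction of Fursikov and Imanuvilov \cite{FI96} now gives null
controls. What matters for us is their dependence on $u$.

\begin{lemma}\label{lem:null}
Fix $T\in(0,1]$, an interval $J\Subset(0,T)$, and $R\ge1$. For $u$ in the ball of
radius $R$ of $C([0,T];X)$ there are linear operators
$\mathcal N(u):L^2(J;H)\to L^2(0,T;\mathcal U)$, bounded and Lipschitz in $u$ in
operator norm, such that the solution of
\[
 \cP_uy=F+Q\mathcal N(u)F,\qquad y_0=0,
\]
satisfies $y_T=0$.
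\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:obs} with $O=\omega$, $j=m$ and a fixed large $s$. Consider the
pairs $(\beta,G)\in\mathcal E_T\times L^2$ with $-\partial_t\beta+A\beta=\Pi G$. Let
$\mathcal K$ be their completion for the squared norm
$\|e^{s\alpha}G\|_{L^2}^2+\int_0^T\|Q^*\beta\|^2$. By \eqref{eq:Qstar} and
\eqref{eq:obs}, this quantity controls $I_s(\beta)$. Hence
$l_F(\beta,G)=\int_J\ip F\beta$ is a bounded functional on $\mathcal K$. Define
\[
 \mathcal T_u(\beta,G)=\bigl(e^{s\alpha}(G-G'_u\beta),\,Q^*\beta\bigr).
\]
The operator $\mathcal T_u$ is affine in $u$, and $\mathcal T_0$ is an isometry. By
\eqref{eq:absorb} we have $\|\mathcal T_u-\mathcal T_0\|\le1/2$ if $s$ is large. Set
\[
 (p,g)=-\mathcal T_u(\mathcal T_u^*\mathcal T_u)^{-1}l_F,\qquad\mathcal N(u)F=g .
\]
This is bounded and Lipschitz in $u$, and $\mathcal T_u^*(p,g)=-l_F$. Test the last
identity with $(\beta,G'_u\beta)$, where $\cP_u^*\beta=0$ and $\beta_T\in V^1$. The
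result is $0=\int_0^T\ip{F+Qg}\beta=\ip{y_T}{\beta_T}$. Thus $y_T=0$.
\end{proof}

By \eqref{eq:L}, stirring sees an adjoint solution only through its strain. We
therefore need the following form of unique continuation.

\begin{lemma}\label{lem:ucp}
Let $u\in C([0,1];X)$, let $I\Subset(0,1)$ be an open interval, and let
$O\Subset\Omega$ be a disc. If $U(t,0)v$ vanishes on $I\times O$, then $v=0$. If the
strain of $\beta_t=U(1,t)^*\beta$ vanishes on $I\times O$, then $\beta=0$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:obs} on $I$ and backward uniqueness.

In the second case, $\beta_t$ agrees on $O$ with a rigid motion
$r_t=c(t)+b(t)x^\perp$, where $b,c\in H^1(I)$. The curl of the adjoint equation on
$O$ shows that $b$ is constant. So $\partial_tr$ is a gradient, and
$\widetilde\beta=\beta-r$ solves
\[
 -\partial_t\widetilde\beta-\Delta\widetilde\beta-2(S\widetilde\beta)u=\nabla\pi
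 \quad\text{in }I\times\Omega,\qquad \pi\in L^2(I;H^1).
\]
Both $\beta$ and $r$ have single valued stream functions, so
$\widetilde\beta=\nabla^\perp\psi$. For small $\varepsilon$ take
$\chi\in C_c^\infty(\Omega)$ equal to one on
$\Omega_\varepsilon=\{a<a_\partial-\varepsilon\}\supset O$, and set
$y=\nabla^\perp(\chi\psi)$. Then $y=0$ on $I\times O$, and $\cP_u^*y=\Pi G$ with
\[
 G=-\partial_ty-\Delta y-2(Sy)u-\nabla(\chi\pi).
\]
The source $G$ vanishes in $I\times\Omega_\varepsilon$. Let $t_*$ be a maximum point
of $\ell$ in $I$, and put
$\alpha_\varepsilon=-(a_\partial-\varepsilon)\ell(t_*)^{-k}$. By \eqref{eq:obs},
$\iint e^{2s\alpha}|y|^2\le Ce^{2s\alpha_\varepsilon}$ for all large $s$. Hence $y=0$
on the open set $\{\alpha>\alpha_\varepsilon\}$, which contains
$\{t_*\}\times\Omega_\varepsilon$. Letting $\varepsilon\to0$ shows that $\beta_{t_*}$
is a rigid motion in $\Omega$. It vanishes on $\partial\Omega$, so it is zero.
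Backward uniqueness gives $\beta=0$.
\end{proof}

\section{A frequency bound for tangent planes}\label{sec:finite}

This section shows that a tangent plane cannot remain at high frequency. Fix $n$,
and discs $O_1,\dots,O_n\Subset\omega$ with disjoint closures. Let $k$ be the
largest of their exponents in Lemma~\ref{lem:obs} for $T=1$. For a large parameter
$R$ put
\begin{align}\label{eq:scales}
 p=14+11k,\qquad\tau=R^{-9},\qquad K=R^{p-10}.
\end{align}
Constants may depend on $n$ but not on $R$. A plane with Dirichlet trace $R^p$
loses a factor $e^{-cRK}$ of its volume in time $\tau$. We will show that, with
overwhelming probability, it loses no more than $e^{-CK}$.

\subsection{Test fields}
Consider the divergence free polynomial fields
\[
 p_1=(x_1,-x_2),\quad p_2=(x_2,x_1),\quad p_3=(x_2^2,0),\quad p_4=(0,x_1^2).
\]
Their strains detect every perturbation in a disc. It is essential below that the
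same disc appears on both sides of the estimate.

\begin{lemma}\label{lem:korn}
For every disc $O$ there are $\varepsilon_0,C>0$ with the following property. If
$\|S\beta^i-Sp_i\|_{L^\infty(O)}\le\varepsilon_0$ for $i\le4$, then every divergence
free $v\in L^2(O;\R^2)$ satisfies
\[
 \|v\|_{L^2(O)}\le C\sum_{i=1}^4\|\curl((S\beta^i)v)\|_{H^{-1}(O)} .
\]
\end{lemma}

\begin{proof}
For $\beta^i=p_i$, and with $c=\partial_1v_1-\partial_2v_2$, the four curls are
\[
 -\partial_1v_2-\partial_2v_1,\qquad c,\qquad x_2c-v_2,\qquad x_1c+v_1 .
\]
Since $\operatorname{div}v=0$, they control $Sv$ and $v$ in $H^{-1}(O)$. Second
derivatives of $v$ are combinations of first derivatives of $Sv$, so they are
controlled in $H^{-2}(O)$. Now use Ne\v cas' inequality \cite{Nec66},
$\|g\|_{H^j}\le C(\|g\|_{H^{j-1}}+\|\nabla g\|_{H^{j-1}})$, first with $j=-1$ and then
with $j=0$. Replacing $p_i$ by $\beta^i$ changes the right side by at most
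$C\varepsilon_0\|v\|_{L^2(O)}$, which is absorbed.
\end{proof}

Choose $\phi_{a,i}\in C^\infty_{c,\sigma}(\omega)$ equal to $p_i$ on $O_a$ and to zero
on the other discs. Identify their span $\mathcal F$ with Euclidean
$(\R^4)^n$. Having $n$ discs allows us to impose $n-1$ linear constraints.

\begin{lemma}\label{lem:choose}
Given at most $n-1$ vectors in $H$, there are an index $a$ and
$\phi^1,\dots,\phi^4\in\mathcal F$, of Euclidean norm at most $n$, which are orthogonal in $H$
to these vectors and satisfy $\phi^i=p_i$ on $O_a$.
\end{lemma}

\begin{proof}
Let $P$ be the Euclidean projection onto the subspace of $\mathcal F$ defined by
the constraints, and $P_a$ the projection onto the $a$-th factor. Since
$\sum_a\operatorname{tr}P_a(1-P)P_a\le n-1$, some $a$ has $P_aPP_a\ge1/n$ on that
factor. Take $\phi^i=P(P_aPP_a)^{-1}\phi_{a,i}$.
\end{proof}

\subsection{Noise prevents fast collapse}
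Throughout this subsection,
\begin{align}\label{eq:data}
 \|u_0\|_X\le R,\qquad\|z\|_\Y<3R,\qquad E\in\Gr_n,\quad\cD(E)\le R^{p+1}.
\end{align}
Since $\tau^{3/8}R\to0$, the contraction principle applies to \eqref{eq:mild} and gives
$\|u_t\|_X\le CR$ on $[0,\tau]$. Together with \eqref{eq:L}, it also bounds
$U^z(\tau,0)$ and its first two derivatives in $z$, uniformly in $R$.

The next lemma is the core of the argument. A vector which has collapsed must be
sensitive to the noise.

\begin{lemma}\label{lem:gradient}
There is $C_0$ such that the following holds for large $R$ under \eqref{eq:data}.
Let $v\in E$ be a unit vector with $\|U^z(\tau,0)v\|\le e^{-C_0K}$. Given at most
$n-1$ vectors in $H$, there is $\phi\in\mathcal F$ orthogonal to them, with Euclidean
norm at most $n$, such that
\[
 \bigl\|D_z\ip\phi{U^z(\tau,0)v}\,\Gamma\bigr\|_{\cH^*}\ge e^{-C_0K}.
\]
The vectors $v$ and $\phi$ are held fixed in the differentiation.
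\end{lemma}

\begin{proof}
Take $a$ and $\phi^1,\dots,\phi^4$ from Lemma~\ref{lem:choose}, and put
$v_t=U(t,0)v$.

\emph{The perturbation is visible in $O_a$.} By Lemma~\ref{lem:trace} for lines,
$\|v_t\|_1^2\le CR^{p+1}\|v_t\|^2$ on $[0,\tau]$, and $\|v_t\|\ge e^{-CK}$ for
$t\le2R^{-11}$. For this step only, extend $u$ by zero to $(\tau,1]$, so that
$\|v_t\|\le\|v_\tau\|$ there. Apply Lemma~\ref{lem:obs} with $T=1$, $j=0$ and $s=CR^4$.
For $R^{-11}\le t\le2R^{-11}$ we have $s|\alpha|\le CR^{4+11k}=CK$. Therefore
\[
 e^{-CK}\le\sup_{t\le\tau}\|v_t\|_{L^2(O_a)}+\|v_\tau\| .
\]
If $C_0$ is large, some $t_0\in[0,\tau]$ has $\|v_{t_0}\|_{L^2(O_a)}\ge e^{-CK}$.

\emph{A test field detects it.} Put $\beta^i_t=U(\tau,t)^*\phi^i$. The operator
$L_u^*$ maps $V^{17/8}$ to $V^{3/8}$ with norm at most $CR$. The mild adjoint
equation then gives
\[
 \sup_{t\le\tau}\|\beta_t^i-\phi^i\|_{17/8}\le C\tau^{1/8}R\longrightarrow0 .
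\]
As $V^{17/8}\subset C^1$, Lemma~\ref{lem:korn} applies in $O_a$. It gives an index
$i$ and a unit vector $h_0=\nabla^\perp\psi$, with $\psi\in H_0^1(O_a)$, such that
\[
 \int h_0\cdot\Theta_{t_0}\ge e^{-CK},\qquad\Theta_t=2(S\beta^i_t)v_t .
\]
We take $\phi=\phi^i$. The field $\Theta_t$ is bounded by $C$ in $L^2$ and by $R^C$
in $H^1$. It is also H\"older continuous in time in $L^2$, with a fixed exponent and
constant $R^C$. This follows by interpolation from the bounds on $v$ and $\beta^i$ in
$H^1(0,\tau;H)$. Mollify $h_0$, and average in time near $t_0$, both at a scale
$e^{-CK}$. We obtain $h\in C^\infty_{c,\sigma}(\omega)$, supported in a fixed disc
$\omega'\Subset\omega$, and $\varrho\in C_c^\infty(0,\tau)$ such that
\begin{align}\label{eq:test}
 \int_0^\tau\varrho\int h\cdot\Theta\ge e^{-CK},\qquad
 \|h\|_{H^1}+\|\varrho\|_{H^1}\le e^{CK}.
\end{align}

\emph{The noise can reach it.} Let $\cP_u^*\gamma=\Pi\Theta$ with $\gamma_\tau=0$. Then
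$\|\gamma\|_{L^2(0,\tau;V^2)}\le C$. If $y$ is the response to $g$, then
\eqref{eq:L} and \eqref{eq:dU} give
\[
 D_z\ip\phi{U(\tau,0)v}[\Gamma g]=\int_0^\tau\!\!\int y\cdot\Theta
 =\int_0^\tau\ip{Q^*\gamma}g .
\]
So the norm to be estimated is $\delta=\|Q^*\gamma\|_{L^2(0,\tau;\mathcal U)}$. By
\eqref{eq:Qstar} and interpolation,
$\|\gamma\|_{L^2(0,\tau;H^1(\omega'))}\le C\delta^{1/(m+2)}$. Testing the equation for
$\gamma$ with $\varrho h$ yields
\[
 \int_0^\tau\varrho\int h\cdot\Theta
 \le CR\,\|\varrho\|_{H^1}\|h\|_{H^1}\,\delta^{1/(m+2)} .
\]
With \eqref{eq:test}, this proves $\delta\ge e^{-CK}$. Enlarge $C_0$ to finish.
\end{proof}

We pass from vectors to planes, one singular value at a time.

\begin{proposition}\label{prop:collapse}
There is $C$ such that, for large $R$, $\|u_0\|_X\le R$ and $\cD(E)\le R^{p+1}$,
\[
 \bP\bigl\{\|z\|_\Y\le R,\ J_\tau(E)<e^{-CK}\bigr\}\le Ce^{-K}.
\]
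\end{proposition}

\begin{proof}
Let $\sigma_1\ge\dots\ge\sigma_n>0$ be the singular values of $U=U^z(\tau,0)$ on
$E$, with $Ub_j=\sigma_jw_j$ for orthonormal families $(b_j)$ and $(w_j)$. Put
$\theta_r=e^{-c_rK}$, where $C_0\le c_1\le c_2\le\cdots$ will be chosen inductively.
Let $\mathcal A_r$ be the event that $\|z\|_\Y\le R$ and that $r$ is the first index with
$\sigma_r<\theta_r$. It suffices to arrange $\bP(\mathcal A_r)\le Ce^{-K}$ for each $r$.

Consider the Hilbert space valued map $F(z)=\wedge^r(U^z(\tau,0)|_E)$. On $\mathcal A_r$
we have $\|F\|\le C\theta_r$. Fix $z\in\mathcal A_r$, and apply Lemma~\ref{lem:gradient} to
$v=b_r$ and $w_1,\dots,w_{r-1}$. Freeze all these vectors. Then
\[
 \ip{w_1\wedge\dots\wedge w_{r-1}\wedge\phi}{F(b_1\wedge\dots\wedge b_r)}
\]
is the determinant of a matrix which is diagonal at $z$. Its diagonal entries there
are $\sigma_1,\dots,\sigma_{r-1}$ and $\ip\phi{Ub_r}=O(\theta_r)$. Differentiating the
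determinant gives
\[
 \|DF(z)\Gamma\|\ge c\,\theta_1\cdots\theta_{r-1}e^{-C_0K}-C\theta_r .
\]
Choose $c_r=2(C_0+c_1+\dots+c_{r-1})+1$. Lemma~\ref{lem:smallball} then gives
$\bP(\mathcal A_r)\le Ce^{-K}$.
\end{proof}

Iterating over scales removes all dependence on the initial plane.

\begin{theorem}\label{thm:frequency}
Let $u$ be a stationary solution. For all $n$ and $q<\infty$ there is $C$ such that
$\sup_{t\ge1}\bE\,\cD(E_t)^q\le C$, for every random $E\in\Gr_n$ such that $(u_0,E)$ is
independent of the future noise. Over an ergodic stationary measure, every
$\lambda_n$ is finite.
\end{theorem}

\begin{proof}
Write $\cD_t=\cD(E_t)$. We claim that for $t\in[1/2,1]$, large $R$ and every $q$,
\begin{align}\label{eq:recursion}
 \bP\{\cD_t>R^p\}\le\bP\{\cD_{t-\tau}>R^{p+1}\}+C_qR^{-q}.
\end{align}
Restart the equation at time $t-\tau$ with a fresh driver $z$. By
Lemma~\ref{lem:moments} and Fernique's theorem, $\|u_{t-\tau}\|_X\le R$ and
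$\|z\|_\Y\le R$ outside an event of probability $C_qR^{-q}$. Suppose these bounds hold
and $\cD_t>R^p$. Since $R^2\tau\le1$, Lemma~\ref{lem:trace} gives $\cD_r\ge cR^p$ for all
$r\in[t-\tau,t]$. By the same lemma, the Jacobian over this interval is at most
$e^{-c\tau R^p}=e^{-cRK}$. On $\{\cD_{t-\tau}\le R^{p+1}\}$, this has conditional
probability at most $Ce^{-K}$ by Proposition~\ref{prop:collapse}. This proves
\eqref{eq:recursion}.

Iterate \eqref{eq:recursion} from $t=1$, with $R_0=R$ and $R_{j+1}=R_j^{1+1/p}$. For
large $R$ the time steps add up to less than $1/2$. Almost surely
$\sup_{[1/2,1]}\cD_t<\infty$, by smoothing and injectivity, so the remainder in the
iteration tends to zero. Thus $\bP\{\cD_1>R^p\}\le C_qR^{-q}$. Stationarity extends the
moment bound to all $t\ge1$.

Finally, Lemma~\ref{lem:trace} gives
$\log(J_t/J_1)\ge-C\int_1^t(\cD_r+\|u_r\|_X^2)\dd r$. By Fatou's lemma,
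$\limsup t^{-1}\log J_t>-\infty$ almost surely. Since $J_t\le\|{\wedge^n}U(t,0)\|$, the
sum $\lambda_1+\dots+\lambda_n$ is finite.
\end{proof}

\section{Bridges and the derivative cocycle}\label{sec:bridge}

This section shows that the derivative cocycle retains some freedom when both
endpoints of the trajectory are fixed. Fix $u_0\in X$. For $T\in(0,1]$, write
$z'\sim_Tz$ if $u^{z'}=u^z$ on $[T,1]$.

The first lemma says that a bridge can imitate a short stirring by any field
supported in $\omega$. The function $\Psi$ may be chosen after $z$, so no measurable
selection will be needed.

\begin{lemma}\label{lem:bridge}
Let $T\in(0,1)$ and let $Z\subset\Y$ be Borel. Almost every $z\in Z$ has the following
property. Let $\Psi$ be a $C^1$ function near $U^z(T,0)$ in $\cL(H)$. Suppose that
$\Psi(U^{z'}(T,0))=0$ for all $z'\in Z$ near $z$ with $z'\sim_Tz$. Then
\[
 D\Psi(U^z(T,0))\bigl[L_hU^z(T,0)\bigr]=0
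 \qquad\text{for all }h\in C^\infty_{c,\sigma}(\omega).
\]
\end{lemma}

\begin{proof}
Fix $h$, an open ball $\mathsf B\subset\Y$, an open interval $J\Subset(0,T)$, a function
$\varrho\in C_c^\infty(J)$, and $\varepsilon>0$. Put $y^0=\varrho h$. Then
$\cP_{u^z}y^0=\Pi G(z)$, where
\[
 G(z)=\partial_ty^0-\Delta y^0+u^z\cdot\nabla y^0+y^0\cdot\nabla u^z
 \in L^2(J\times\omega).
\]
Each point of $\mathsf B$ has a neighbourhood on which
$\|G(z)-\psi\|_{L^2}<\varepsilon$ for one fixed $\psi\in C_c^\infty(J\times\omega;\R^2)$.
On this neighbourhood define
\[
 F(z)=\Pi(\psi-G(z)),\qquad
 \mathcal V(z)=Q^{-1}\Pi\psi+\mathcal N(u^z)F(z),
\]
and extend the control by zero after time $T$. By Lemma~\ref{lem:null}, the response
to $\mathcal V(z)$ is $y^0+y^1$, where $y^1$ vanishes on $[T,1]$. The energy estimate
gives $\|y^1\|_{L^4((0,T)\times\Omega)}\le C\varepsilon$, with $C$ depending only on
$\mathsf B$, $T$ and $J$.

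Let $\chi$ be a Lipschitz cutoff supported in the neighbourhood and equal to one on
a smaller neighbourhood $\mathsf O$. Let $\mathsf T_a$ be the flow of the bounded
Lipschitz field $\chi\Gamma\mathcal V$ on $\Y$. The response vanishes on $[T,1]$ at
every point, so $\mathsf T_az\sim_Tz$ for all $a$. Moreover
$\mathsf T_a=\mathrm{id}+\Gamma G_a$, where $G_a:\Y\to\cH$ has supremum norm and
Lipschitz constant $O(a)$. By Lemma~\ref{lem:ramer}, $(\mathsf T_a)_\#\bP\to\bP$ in
total variation as $a\to0$. Approximating $\mathbf 1_Z$ by bounded continuous
functions, we deduce that $\mathbf 1_Z\circ\mathsf T_a\to\mathbf 1_Z$ in $L^1(\bP)$. So
there is a sequence $a_j\downarrow0$ such that, for almost every $z\in Z$, we have
$\mathsf T_{a_j}z\in Z$ for all large $j$.

Take such a point $z\in\mathsf O$, and $\Psi$ as in the statement. The function
$a\mapsto\Psi(U^{\mathsf T_az}(T,0))$ vanishes at $0$ and at $a_j$ for large $j$. Its
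derivative at $0$ is therefore zero. By \eqref{eq:dU},
\[
 \bigl|D\Psi\bigl[\dot U_T[\varrho h]\bigr]\bigr|\le C\varepsilon\|D\Psi\| .
\]
Countably many of the sets $\mathsf O$ cover $\mathsf B$. Let $\varepsilon\to0$ along a
sequence, and exhaust $\Y$ by balls. Outside a null set which does not depend on
$\Psi$, we obtain $D\Psi[\dot U_T[\varrho h]]=0$.

Now let $\varrho$ run through a sequence of probability densities concentrating at
$T$. The operator $L_hU(t,0)$ is compact and norm continuous for $t$ near $T$, and
$U(T,t)\to\mathrm{id}$ strongly. Hence $\dot U_T[\varrho h]\to L_hU(T,0)$ in norm.
Finally $\|L_hU(T,0)\|\le C\|h\|_X$, so countably many $h$ suffice.
\end{proof}

Applying the lemma twice produces a commutator, whose symbol is explicit. Write
$U^z=U^z(1,0)$, and let $H_{\mathbb C}$ be the complexification of $H$.

\begin{proposition}\label{prop:rankone}
Let $Z\subset\Y$ be Borel. Almost every $z\in Z$ has the following property. Let $\Phi$
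be a complex valued $C^2$ function near $U^z$ in $\cL(H)$. Suppose that
$\Phi(U^{z'})=0$ for all $z'\in Z$ near $z$ with $u^{z'}_1=u^z_1$. Then there are no
nonzero $v,\beta\in H_{\mathbb C}$ such that
\begin{align}\label{eq:rankone}
 D\Phi(U^z)[M]=\ip\beta{Mv}\qquad\text{for all }M\in\cL(H).
\end{align}
\end{proposition}

\begin{proof}
For rational $T\in(0,1)$, let $Z_T'\subset Z$ be a Borel set, of full measure in $Z$, on
which Lemma~\ref{lem:bridge} holds for $Z$. Let $Z''_T\subset Z'_T$ be such a set for
$Z'_T$. Take $z\in\bigcap_TZ''_T$, and suppose that \eqref{eq:rankone} holds. Put
$v_t=U^z(t,0)v$ and $\beta_t=U^z(1,t)^*\beta$.

Fix a rational $T$ and write $U_+=U^z(1,T)$. This operator is the same for all
$z'\sim_Tz$. It maps $V^{-1}$ to $H$, so $U_+L_h$ is bounded on $H$. Hence
\[
 \Psi_h(M)=D\Phi(U_+M)[U_+L_hM]
\]
is $C^1$ near $U^z(T,0)$. Apply the lemma to $M\mapsto\Phi(U_+M)$. It shows that
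$\Psi_h(U^{z'}(T,0))=0$ for all $z'\in Z_T'$ near $z$ with $z'\sim_Tz$. Apply it again,
now to $\Psi_h$ and $Z'_T$. With $M=U^z(T,0)$ we get
\[
 D^2\Phi(U^z)[U_+L_{h'}M,U_+L_hM]+\ip{\beta_T}{L_hL_{h'}v_T}=0 .
\]
The first term is symmetric in $h$ and $h'$. Therefore
\begin{align}\label{eq:commutator}
 \ip{\beta_T}{(L_hL_{h'}-L_{h'}L_h)v_T}=0,\qquad h,h'\in C^\infty_{c,\sigma}(\omega).
\end{align}
By bilinearity this holds for complex $h,h'$ as well.

Let $\chi\in C_c^\infty(\omega)$ be real, let $\xi\in\R^2$, and put
\[
 h_N=(\mathrm iN)^{-1}\nabla^\perp(\chi e^{\mathrm iN\xi\cdot x})
 =\chi\xi^\perp e^{\mathrm iN\xi\cdot x}+O(|N|^{-1}).
\]
Since $v_T\in H^1$, the field $v_T\cdot\nabla h_N+h_N\cdot\nabla v_T$ differs by $O(1)$
in $L^2$ from $\nabla^\perp(\chi(v_T\cdot\xi)e^{\mathrm iN\xi\cdot x})$. The latter field
lies in $H$, so $\Pi$ fixes it. Thus
\[
 L_{h_N}v_T=-\mathrm iN\chi\,(v_T\cdot\xi)\,\xi^\perp e^{\mathrm iN\xi\cdot x}+O(1)
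 \quad\text{in }L^2,
\]
and \eqref{eq:L} gives
\[
 \ip{\beta_T}{L_{h_{-N}}L_{h_N}v_T}
 =-2\mathrm iN\int\chi^2(v_T\cdot\xi)\bigl(\xi^\perp\cdot(S\beta_T)\xi^\perp\bigr)+O(1).
\]
By \eqref{eq:commutator} the left side is even in $N$, so the integral vanishes.
Hence, at almost every point of $\omega$, the product of the two complex
polynomials $v_T\cdot\xi$ and $\xi^\perp\cdot(S\beta_T)\xi^\perp$ is identically zero in
$\xi$. One factor must vanish, that is,
\[
 v_T\otimes S\beta_T=0\quad\text{in }\omega .
\]
By continuity this extends to all $T\in(0,1)$. The field $v_t(x)$ is continuous for
$t>0$. If it vanishes on $(0,1)\times\omega$, then $v=0$ by Lemma~\ref{lem:ucp}.
Otherwise $S\beta_t$ vanishes on an open cylinder, and the same lemma gives $\beta=0$.
In both cases the lemma is applied to real and imaginary parts.
\end{proof}

\section{Simplicity and uniqueness}\label{sec:proof}

We now combine Theorem~\ref{thm:frequency} with Proposition~\ref{prop:rankone}. Let
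$(u_t)_{t\in\R}$ be the stationary solution with ergodic marginal $\mu$.

\subsection{Oseledets spaces and the invariance principle}
By \eqref{eq:L} and Lemma~\ref{lem:moments}, the variable
$\sup_{0\le s\le t\le1}\log^+\|U(t,s)\|$ is integrable. So the multiplicative ergodic
theorem for compact injective cocycles \cite{Rue82,LL10} applies. By
Theorem~\ref{thm:frequency}, there are infinitely many distinct exponents
$\gamma_1>\gamma_2>\cdots$, and they are finite. The theorem gives finite dimensional
equivariant spaces $G^j_t$ and equivariant splittings
\[
 H=E^j_t\oplus F^j_t,\qquad E^j_t=G^1_t\oplus\dots\oplus G^j_t,\qquad
 F_t^{j-1}=G_t^j\oplus F_t^j,
\]
whose projections grow subexponentially in time. Nonzero vectors of $G^j$ have
exponent $\gamma_j$ in both time directions, and the norm of the cocycle on $F^j$ has
exponent $\gamma_{j+1}$. The space $E^j_t$ is a measurable function of the past
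$u|_{(-\infty,t]}$. The space $F^j_t$ is a measurable function of the future
$u|_{[t,\infty)}$. We put $E^0=\{0\}$ and $F^0=H$.

We use the invariance principle in the following form \cite{Led86}; see also
\cite{AV10}.

\begin{theorem}[Ledrappier]\label{thm:led}
Let $\theta$ be an invertible measure preserving map of a standard probability
space. Let $\mathcal B$ be a $\sigma$-field with $\theta^{-1}\mathcal B\subset\mathcal B$ whose
translates generate. Let $M$ be a $\mathcal B$ measurable map into $GL_d(\R)$ with
$\log\|M^{\pm1}\|$ integrable. If all exponents of the cocycle generated by $M$
coincide, then every measurable equivariant family of probability measures on
$\mathbb P(\R^d)$ is $\mathcal B$ measurable, up to null sets.
\end{theorem}

The link with Proposition~\ref{prop:rankone} is the following consequence of
Furstenberg's lemma. It is the reason for allowing complex vectors.

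\begin{lemma}\label{lem:stabiliser}
Let $d\ge2$, and let $\mathsf G\subset GL_d(\R)$ be the stabiliser of a probability measure
on $\mathbb P(\R^d)$. There are nonzero $v,b\in\mathbb C^d$, and a smooth complex function
$\psi$ near the identity which vanishes on $\mathsf G$, such that
$D\psi(\mathrm{id})[Y]=b\cdot Yv$.
\end{lemma}

\begin{proof}
The group $\mathsf G$ is closed, hence an embedded submanifold. It suffices to find
$v,b$ with $b\cdot Yv=0$ for all $Y$ in its Lie algebra.

Suppose that some proper subspace has positive mass. Among such subspaces of least
dimension, finitely many have maximal mass, and $\mathsf G$ permutes them. Its Lie
algebra preserves each of them. Take $v$ in one of them and $b$ orthogonal to it.

Otherwise the image of $\mathsf G$ in $PGL_d(\R)$ is compact \cite{Fur63}. In a suitable
basis, every $Y$ in the Lie algebra is then a scalar plus an antisymmetric matrix.
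Take $v=b=(1,\mathrm i,0,\dots,0)$.
\end{proof}

\subsection{Proof of the main theorem}
Three objects are independent: the past $u|_{(-\infty,0]}$, the driver $z$ on $[0,1]$,
and the increments $W^+$ of the noise after time $1$. Any function of
$u|_{[1,\infty)}$ is a function of $(u_1,W^+)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Simplicity.} Suppose that $d=\dim G^j\ge2$. By compactness of the fibres, there
is a measurable family of probability measures $\mathfrak m_t$ on $\mathbb P(G_t^j)$,
$t\in\mathbb Z$, which is stationary and equivariant. Let $\mathfrak m^-$ and $\mathfrak m^+$ be
its images under the isomorphisms
\[
 G^j\to E^j/E^{j-1},\qquad G^j\to F^{j-1}/F^j .
\]
The cocycles induced on these two quotients have the single exponent $\gamma_j$.
Their norms are bounded by $\|U(1,0)\|$. The positive part of their log determinant is
thus integrable, and its Birkhoff averages tend to the finite number $d\gamma_j$. So the
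log determinant is integrable, and therefore so is the log norm of the inverse.

Trivialise $F^{j-1}/F^j$ by an orthonormal frame depending on the future.
Theorem~\ref{thm:led} shows that $\mathfrak m^+_1$ is a function of $u|_{[1,\infty)}$.
The same theorem, applied to the inverse cocycle on $E^j/E^{j-1}$, shows that
$\mathfrak m^-_0$ is a function of $u|_{(-\infty,0]}$.

For $M\in\cL(H)$ near $U=U(1,0)$, define
\[
 \Sigma(M):E_0^j/E_0^{j-1}\longrightarrow F_1^{j-1}/F_1^j
\]
as follows. Given $v\in E_0^j$, there is a unique $e(M)\in E_0^{j-1}$ with
$M(v-e(M))\in F_1^{j-1}$. Send the class of $v$ to the class of $M(v-e(M))$. The map
$\Sigma$ is smooth and $\Sigma(U)$ is invertible. Equivariance says that, almost surely,
\begin{align}\label{eq:rigid}
 \Sigma(U)_\#\mathfrak m_0^-=\mathfrak m_1^+ .
\end{align}

By Fubini's theorem we can fix the past and $W^+$ so that all of this holds for $z$
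in a Borel set $Z$ of full measure. Take $z\in Z$ as in
Proposition~\ref{prop:rankone}. If $z'\in Z$ and $u_1^{z'}=u_1^z$, then the four
subspaces defining $\Sigma$ and the two measures in \eqref{eq:rigid} are the same for
$z$ and $z'$. Hence $\Sigma(U^z)^{-1}\Sigma(U^{z'})$ stabilises $\mathfrak m_0^-$. With $v,b,\psi$
from Lemma~\ref{lem:stabiliser}, the function
\[
 \Phi(M)=\psi\bigl(\Sigma(U^z)^{-1}\Sigma(M)\bigr)
\]
satisfies the hypothesis of Proposition~\ref{prop:rankone}.

Represent $v$ by a vector in the complexification of $G_0^j$, so that $e(U^z)=0$.
Regard $b\circ\Sigma(U^z)^{-1}$ as a functional on $F_1^{j-1}$ which vanishes on $F_1^j$.
Extend it by zero on $E_1^{j-1}$. This defines a nonzero $\beta\in H_{\mathbb C}$. Since
$U^zE_0^{j-1}=E_1^{j-1}$,
\[
 D\Phi(U^z)[M]=\ip\beta{Mv-U^z\,De(U^z)[M]}=\ip\beta{Mv}.
\]
This contradicts the proposition. Thus every $G^j$ is a line and
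$\gamma_j=\lambda_j$, which proves (i).

\emph{Transversality.} Let $\mathcal G\subset X$ be a Borel set of full $\mu$ measure from
whose points the forward conclusions of the multiplicative ergodic theorem hold
almost surely. Fix $u_0\in\mathcal G$ and $E\in\Gr_n$. We claim that
\begin{align}\label{eq:transverse}
 E\cap F_0^n=\{0\}\quad\text{almost surely}.
\end{align}
As $F_0^n=U(1,0)^{-1}F_1^n$, this says that the map $E\to H/F_1^n$ induced by $U^z$ has
rank $n$. Suppose it fails. Then for some $r<n$ and some $W^+$, the rank equals $r$ on a
set $Z$ of drivers of positive measure. Take $z\in Z$ as in
Proposition~\ref{prop:rankone}. Choose $v\ne0$ in the kernel of the induced map, and
$\beta\ne0$ orthogonal to $F_1^n+U^zE$. The $n\times n$ matrices of rank $r$ form a manifold,
and $\beta\otimes v$ is normal to it at the induced map. So there is a smooth $\Phi$ which
vanishes on nearby operators inducing a map of rank $r$, and which satisfies
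\eqref{eq:rankone}. Since $F^n_1$ depends on $z$ only through $u_1$, this is again a
contradiction.

By \eqref{eq:transverse}, $E$ is the graph of a linear map from $E_0^n$ to $F_0^n$.
Comparing the growth rates on these two spaces gives
\begin{align}\label{eq:attract}
 \operatorname{dist}(E_t,E^n_t)\le e^{(\lambda_{n+1}-\lambda_n)t+o(t)},\qquad
 J_t(E)=e^{(\lambda_1+\dots+\lambda_n)t+o(t)}.
\end{align}
This proves (iii), after removing from $\mathcal G$ a null set which does not depend on $E$.

\emph{Uniqueness.} The process $(u_t,E^n_t)$ is stationary, and $(u_0,E^n_0)$ is
independent of the future noise. Hence its law $\widehat\mu_n$ is invariant. Start
instead from any invariant law with first marginal $\mu$. By \eqref{eq:attract}, the
law of $(u_t,E_t)$ converges weakly to $\widehat\mu_n$. So the two laws are equal, which
proves (ii).
\end{proof}

\subsection{Proof of the corollaries}

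\begin{proof}[Proof of Corollary~\ref{cor:FK}]
The moment bounds follow from Lemma~\ref{lem:moments} and from
Theorem~\ref{thm:frequency} with $E=E_0^n$. By \eqref{eq:L} the integrand is therefore
integrable. Lemma~\ref{lem:trace} expresses $\log J_t(E_0^n)$ as the time integral of
\[
 -\cD(E)+\sum_i\ip{e_i}{L_ue_i}=-\cD(E)-\sum_i\int_\Omega e_i\cdot(Su)e_i
\]
along the stationary process. Birkhoff's theorem and \eqref{eq:attract} give the
formula.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unforced}]
We first show that the transition law $P_1(u_0,\cdot)$ of \eqref{eq:sns} is continuous
in total variation for $u_0\in X$. Let $w\in X$ be small. Let $\vartheta$ be a smooth
function of time, equal to one near $0$ and to zero near $1$. For $a\in[0,1]$, let $u$
and $U$ correspond to the data $(u_0+aw,z)$. Using Lemma~\ref{lem:null} with $T=1$, put
\[
 \mathcal V_a(z)=-\mathcal N(u)\bigl(\vartheta'U(\cdot,0)w\bigr).
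\]
The solution of $\cP_uy=Q\mathcal V_a$ with $y_0=w$ vanishes at time $1$, as one sees by
subtracting $\vartheta U(\cdot,0)w$. Cut $\mathcal V_a$ off outside the ball of radius $R+1$
in $\Y$, and solve $\partial_az=\Gamma\mathcal V_a(z)$. If $\|z\|_\Y\le R$ initially and $w$ is
small, then $u_1$ does not depend on $a$. Lemma~\ref{lem:ramer} gives
\[
 \|P_1(u_0+w,\cdot)-P_1(u_0,\cdot)\|_{\rm TV}\le C_R\|w\|_X+\bP\{\|z\|_\Y>R\},
\]
which proves the continuity. Consequently, distinct ergodic stationary measures
have disjoint supports in $X$.

Now let $f=0$. The energy inequality makes a ball of $H$ recurrent \cite{KS12}. From
any ball of $H$, every neighbourhood of $0$ in $X$ is reached in a fixed time with
probability bounded below. Indeed, it suffices to keep the driver small on enough
unit intervals, and to use energy decay and smoothing. So $0$ lies in the support of
every stationary measure. Hence $\mu$ is unique, and so is $\widehat\mu_n$ by
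Theorem~\ref{thm:main}(ii).

The function $P_1(\cdot,\mathcal G)$ is continuous and equals one $\mu$ almost everywhere.
It therefore exceeds $1/2$ on a neighbourhood of $0$, which the chain visits infinitely
often. From any $u_0\in H$ the chain thus enters $\mathcal G$ almost surely. The strong
Markov property gives (iii).
\end{proof}

\appendix

\section{Base and linearisation estimates}

With no-slip walls there is no enstrophy balance, and the usual Gronwall bound is
too large to be integrated. The next lemma provides the moments needed in
Section~\ref{sec:finite}. The gain comes from the analytic family argument for
commutators of Coifman, Rochberg and Weiss \cite{CRW}.

\begin{lemma}\label{lem:moments}
Every stationary solution satisfies $\bE\sup_{0\le t\le1}\|u_t\|_X^q<\infty$ for all
$q<\infty$.
\end{lemma}

\begin{proof}
Let $R=2+\sup_{[0,1]}\|u_t\|+\|z\|_\Y$. The exponential energy estimates \cite{KS12} and
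Fernique's theorem give $\bE e^{cR^2}<\infty$ for some $c>0$. By stationarity it
suffices to prove the pathwise bound
\begin{align}\label{eq:RCR}
 \sup_{1/2\le t\le1}\|u_t\|_X\le R^{CR}.
\end{align}

We first show that, for $0<\sigma\le1/8$,
\begin{align}\label{eq:smallcomm}
 |\ip{B(y,y)}{A^\sigma y}|\le C\sigma\|y\|\,\|y\|_{1+\sigma}^2 .
\end{align}
We may take $y$ to be a finite sum of eigenfunctions. Put $w=A^{\sigma/2}y$ and consider
the entire function $\phi(\zeta)=\ip{B(y,A^{-\zeta/2}w)}{A^{\zeta/2}w}$. Then $\phi(0)=0$, and
$\phi(\sigma)$ is the quantity to be bounded. Extension by zero maps $V^r$ into
$H^r(\R^2)$ for $0\le r\le1$. For $|a|\le1/8$, multiplication maps
$H^{1/2}\times H^{3/4-a}$ into $H^{1/4-a}$. Hence, for $|\zeta|\le1/8$,
\[
 |\phi(\zeta)|\le C\|y\|_{1/2}\|w\|_{3/4}^2\le C\|y\|\,\|y\|_{1+\sigma}^2 .
\]
The Schwarz lemma gives \eqref{eq:smallcomm}.

Now let $y=u-z$, so that $\|y\|\le CR$ and $\partial_ty+Ay+B(y,y)=g$, where
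$g=f+L_zy-B(z,z)$. By \eqref{eq:L}, $\|g\|_{-1}\le CR^2$ and
$\|g\|\le CR^2+CR\|y\|_1$. The energy identity gives
$\int_0^1(\|y\|_1^2+\|g\|^2)\le R^C$. Choose $t_0\le1/4$ with $\|y_{t_0}\|_1\le R^C$. After
that time $y$ is a strong solution.

Take $\sigma=c/R$ with $c$ small, and test the equation with $A^\sigma y$. By
\eqref{eq:smallcomm} the nonlinear term is absorbed, so
$\frac{\dd}{\dd t}\|y\|_\sigma^2\le C\|g\|\|y\|_1$. Thus $\|y\|_\sigma\le R^C$ on $[t_0,1]$.
With $\theta=\sigma/(2-\sigma)$, interpolation and Young's inequality give
\[
 |\ip{B(y,y)}{Ay}|\le C\|y\|_{1/2}\|y\|_{3/2}\|y\|_2
 \le C\|y\|_\sigma^{1+\theta}\|y\|_2^{2-\theta}\le\tfrac12\|y\|_2^2+R^{CR}.
\]
Testing with $Ay$ now yields $\|y\|_1\le R^{CR}$ on $[t_0,1]$. Finally
$B:V^1\times V^1\to V^{-1/2}$ is bounded, so the mild equation from $t_0$ gives
\eqref{eq:RCR}.
\end{proof}

We also used the classical inequality for Dirichlet quotients \cite{BT73}, written
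for planes.

\begin{lemma}\label{lem:trace}
Let $u\in C([0,T];X)$ and $E\in\Gr_n$, and let $(e_i)$ be an orthonormal basis of
$E_t$. For almost every $t>0$,
\[
 \frac{\dd}{\dd t}\log J_t=-\cD(E_t)+\sum_i\ip{e_i}{L_ue_i},\qquad
 \frac{\dd}{\dd t}\cD(E_t)\le C\|u\|_X^2\cD(E_t).
\]
The sum is bounded in absolute value by $C\sqrt n\,\|u\|_X\cD(E_t)^{1/2}$.
\end{lemma}

\begin{proof}
The first formula is Liouville's. Let $P^\perp$ be the projection onto $E_t^\perp$.
The basis can be transported by $\dot e_i=P^\perp(-A+L_u)e_i$. Then
\[
 \frac{\dd}{\dd t}\cD=\sum_i\bigl(-2\|P^\perp Ae_i\|^2+2\ip{P^\perp Ae_i}{L_ue_i}\bigr)
 \le\frac12\sum_i\|L_ue_i\|^2 .
\]
Both bounds now follow from \eqref{eq:L}.
\end{proof}

\section{Two Gaussian estimates}

Let $\mathcal K$ be a separable Hilbert space. If $T:\Y\to\mathcal K$ is bounded and linear,
then $\|T\Gamma\|_{\HS}^2=\bE\|Tz\|^2\le C\|T\|^2$. More generally, let $G:\Y\to\mathcal K$ be
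Lipschitz. Condition on finitely many Gaussian coordinates, apply Rademacher's
theorem and the linear bound, and pass to the limit. This shows that $G$ lies in all
the Malliavin spaces $\mathbb D^{1,q}(\mathcal K)$, with
\begin{align}\label{eq:HS}
 \|\nabla G\|_{\HS}\le C\operatorname{Lip}(G).
\end{align}
See \cite{Bog} for the Malliavin derivative $\nabla$ and its adjoint $\nabla^*$.

\begin{lemma}\label{lem:ramer}
There are $\delta_0,C>0$ with the following property. If $G:\Y\to\cH$ has supremum norm
and Lipschitz constant at most $\delta\le\delta_0$, then
$\|(\mathrm{id}+\Gamma G)_\#\bP-\bP\|_{\rm TV}\le C\delta$.
\end{lemma}

\begin{proof}
Ramer's formula \cite{Ram74,UZ} has the following consequence, recorded in
\cite[Lemma~4.8]{LLL}. Suppose that $G$ lies in every $\mathbb D^{1,q}(\cH)$, that
$\|G\|_\cH+\|\nabla G\|_{\HS}\le C\delta$, and that $\|\nabla G\|_{\rm op}\le1/2$. Then the shifted
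law has relative entropy at most $C'\delta^2$ with respect to $\bP$. These hypotheses hold
by \eqref{eq:HS}, and Pinsker's inequality concludes.
\end{proof}

The last estimate is a standard integration by parts, in a form which allows values
in a Hilbert space.

\begin{lemma}\label{lem:smallball}
Let $R\ge1$, and let $F:\{\|z\|_\Y<3R\}\to\mathcal K$ be $C^2$, with first and second
derivatives bounded by $M$. For all $\delta,\eta>0$,
\[
 \bP\bigl\{\|z\|_\Y\le R,\ \|F\|\le\delta,\ \|DF\,\Gamma\|\ge\eta\bigr\}\le CM\delta\eta^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\chi:\Y\to[0,1]$ be $1$-Lipschitz, equal to one on the ball of radius $R$, and
supported in the ball of radius $2R$. By \eqref{eq:HS}, the map $\chi\nabla F$ has norm at
most $CM$ in $\mathbb D^{1,2}(\HS(\cH,\mathcal K))$. Put
$\psi(x)=x(1+\|x\|^2/\delta^2)^{-1/2}$. Then $\|\psi\|\le\delta$ and $D\psi\ge0$ everywhere, and
$D\psi\ge2^{-3/2}$ where $\|x\|\le\delta$. Integration by parts gives
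\[
 \bE\,\chi\ip{D\psi(F)\nabla F}{\nabla F}_{\HS}
 =\bE\ip{\psi(F)}{\nabla^*(\chi\nabla F)}\le CM\delta .
\]
The integrand on the left is nonnegative, and is at least $2^{-3/2}\eta^2$ on the event
in question.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV10} A.~Avila and M.~Viana, Extremal Lyapunov exponents: an invariance
principle and applications, \emph{Invent. Math.} 181 (2010).

\bibitem{BT73} C.~Bardos and L.~Tartar, Sur l'unicit\'e r\'etrograde des \'equations
paraboliques et quelques questions voisines, \emph{Arch. Rational Mech. Anal.} 50
(1973).

\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith, Lagrangian chaos and
scalar advection in stochastic fluid mechanics, \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem{Bog} V.~I.~Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.

\bibitem{BV04} C.~Bonatti and M.~Viana, Lyapunov exponents with multiplicity 1 for
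deterministic products of matrices, \emph{Ergodic Theory Dynam. Systems} 24 (2004).

\bibitem{CIPY} M.~Choulli, O.~Yu.~Imanuvilov, J.-P.~Puel and M.~Yamamoto, Inverse source
problem for linearized Navier--Stokes equations with data in arbitrary sub-domain,
\emph{Appl. Anal.} 92 (2013).

\bibitem{CRW} R.~Coifman, R.~Rochberg and G.~Weiss, Factorization theorems for Hardy
spaces in several variables, \emph{Ann. of Math.} 103 (1976).

\bibitem{ER85} J.-P.~Eckmann and D.~Ruelle, Ergodic theory of chaos and strange
attractors, \emph{Rev. Modern Phys.} 57 (1985).

\bibitem{FI96} A.~V.~Fursikov and O.~Yu.~Imanuvilov, \emph{Controllability of Evolution
Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{Fur63} H.~Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math.
Soc.} 108 (1963).

\bibitem{GM89} I.~Ya.~Goldsheid and G.~A.~Margulis, Lyapunov indices of a product of random
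matrices, \emph{Russian Math. Surveys} 44 (1989).

\bibitem{GR85} Y.~Guivarc'h and A.~Raugi, Fronti\`ere de Furstenberg, propri\'et\'es de
contraction et th\'eor\`emes de convergence, \emph{Z. Wahrsch. Verw. Gebiete} 69 (1985).

\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi, Lower bounds on the top
Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes
equations, preprint, 2024.

\bibitem{IPY} O.~Yu.~Imanuvilov, J.-P.~Puel and M.~Yamamoto, Carleman estimates for
parabolic equations with nonhomogeneous boundary conditions, \emph{Chin. Ann. Math.
Ser. B} 30 (2009).

\bibitem{KS12} S.~Kuksin and A.~Shirikyan, \emph{Mathematics of Two-Dimensional
Turbulence}, Cambridge University Press, 2012.

\bibitem{Led86} F.~Ledrappier, Positivity of the exponent for stationary sequences of
matrices, in \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986.

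\bibitem{LLL} Z.~Lian, R.~Liu and K.~Lu, Unique ergodicity for the projective process of
the 2D Navier--Stokes equation with nondegenerate noise, arXiv:2608.18075.

\bibitem{LLLZ} Z.~Lian, R.~Liu, K.~Lu and J.~Zhang, Strange attractors in 2D stochastic
Navier--Stokes equations. Part II: positivity of the top Lyapunov exponent,
arXiv:2612.39534.

\bibitem{LL10} Z.~Lian and K.~Lu, Lyapunov exponents and invariant manifolds for random
dynamical systems in a Banach space, \emph{Mem. Amer. Math. Soc.} 206 (2010).

\bibitem{LXZ} Z.~Liu, S.~Xiang and Z.~Zhang, Exponential mixing for the stochastic
Navier--Stokes equation with localized noise, arXiv:2608.28964.

\bibitem{Nec66} J.~Ne\v cas, Sur les normes \'equivalentes dans $W_p^{(k)}(\Omega)$ et sur la
coercitivit\'e des formes formellement positives, in \emph{\'Equations aux d\'eriv\'ees
partielles}, Presses de l'Universit\'e de Montr\'eal, 1966.

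\bibitem{Puel} J.-P.~Puel, Controllability of Navier--Stokes equations, in
\emph{Optimization with PDE Constraints}, Lect. Notes Comput. Sci. Eng. 101,
Springer, 2014.

\bibitem{PR} S.~Punshon-Smith and T.~Rosati, Unique ergodicity of projective cocycles
over the 2D stochastic Navier--Stokes equations, arXiv:2609.01697.

\bibitem{Ram74} R.~Ramer, On nonlinear transformations of Gaussian measures,
\emph{J. Funct. Anal.} 15 (1974).

\bibitem{Rue78} D.~Ruelle, What are the measures describing turbulence?,
\emph{Progr. Theoret. Phys. Suppl.} 64 (1978).

\bibitem{Rue82} D.~Ruelle, Characteristic exponents and invariant manifolds in Hilbert
space, \emph{Ann. of Math.} 115 (1982).

\bibitem{Shi15} A.~Shirikyan, Control and mixing for 2D Navier--Stokes equations with
space-time localised noise, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).

\bibitem{UZ} A.~S.~\"Ust\"unel and M.~Zakai, \emph{Transformation of Measure on Wiener
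Space}, Springer, 2000.

\end{thebibliography}

\end{document}
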